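\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sidak}{\v{S}id\'ak}

\title{\Sidak's Inequality Studentized!}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We settle, for every sample size $N\ge3$, a question in simultaneous inference that dates from 1967. Let $T_1,\dots,T_k$ be the Student statistics of the $k$ coordinates of a multivariate normal sample, each divided by its \emph{own} sample standard deviation. We prove that
\[
\P\left(|T_1|\le c_1,\dots,|T_k|\le c_k\right)\ \ge\ \prod_{i=1}^k\P\left(|T_i|\le c_i\right)
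\]
for every $k$ and \emph{every} covariance matrix. Thus the \Sidak{} correction is valid for two-sided $t$-tests on arbitrarily correlated normal responses. We write the ratios as scale mixtures of Laplace transforms of quadratic forms, which reduces the question to an inequality for an alternating sum of determinants. The numerators may have a different correlation matrix from the denominators, and in that generality the result is sharp: it holds if and only if there are at least two degrees of freedom. We also treat $F$-tests, sample correlations, Behrens--Fisher statistics and self-normalized Wiener processes.
\end{abstract}

\section{Introduction}

Suppose that $k$ correlated responses are measured on each of $N$ subjects, and that a $t$-interval is reported for each mean. How likely is it that all $k$ intervals cover? If each has level $(1-\alpha)^{1/k}$ and the responses are independent, the answer is $1-\alpha$. The \Sidak{} correction uses the same intervals when the responses are dependent, on the ground that under normality dependence can only help.

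For known variances this was conjectured by Dunn \cite{Dunn} and proved by \Sidak{} \cite{Sidak67} and Khatri \cite{Khatri}: every centered Gaussian vector $V$ satisfies
\begin{equation}\label{sidak}
\P(|V_i|\le b_i\text{ for all }i)\ \ge\ \prod_i\P(|V_i|\le b_i).
\end{equation}
The inequality survives division of all coordinates by one common independent estimate of scale. Different responses, however, have different variances, so each mean is divided by its own sample standard deviation. These $k$ denominators are themselves dependent.

For this situation Halperin \cite{Halperin} proved the inequality when $k=2$. Scott \cite{Scott} published a proof for all $k$ in 1967, but it rested on the claim that (\ref{sidak}) remains true with $|V_i|\ge b_i$ in place of $|V_i|\le b_i$. \Sidak{} \cite{Sidak71,Sidak75} showed that this claim is false. The Studentized inequality was established for correlations of the product form $R_{ij}=b_ib_j$ (\cite{Khatri,Sidak71}), and later under total positivity conditions (\cite{KR}); see also \cite[Chapter 3]{Tong}. To our knowledge, the case of a general covariance matrix has remained open.

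\begin{remark}
Royen's Gaussian correlation inequality \cite{Royen} does not decide the matter. It shows that the sample variances tend to be \emph{small} together. Intervals cover when they are long, so we need the sample variances to be \emph{large} together. For $k\ge3$ this is a different statement, and with one degree of freedom it is precisely the false claim above.
\end{remark}

We now state the result. A correlation matrix is a positive semidefinite matrix with unit diagonal. Given $k\times k$ correlation matrices $R_0$ and $R$, let
\[
Y^0\sim N(0,R_0),\qquad Y^1,Y^2,\ldots\sim N(0,R)
\]
be independent. For an integer $\nu\ge1$, put
\begin{equation}\label{defT}
T_i=\frac{Y_i^0}{\sqrt{X_i}},\qquad X_i=\frac1\nu\sum_{l=1}^\nu (Y_i^l)^2 .
\end{equation}
Each $T_i$ has Student's distribution with $\nu$ degrees of freedom.

\begin{theorem}\label{main}
The inequality
\begin{equation}\label{goal}
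\P(|T_i|\le c_i\text{ for all }i)\ \ge\ \prod_{i=1}^k\P(|T_i|\le c_i)
\end{equation}
holds for all $k$, $R_0$, $R$ and $c_1,\dots,c_k>0$ if and only if $\nu\ge2$.
\end{theorem}

For a sample of size $N$ from $N(\mu,\Sigma)$, the Helmert transformation puts the statistics $\sqrt N(\bar x_i-\mu_i)/s_i$ in the form (\ref{defT}), with $R_0=R$ and $\nu=N-1$. This gives the following.

\begin{corollary}\label{intervals}
Let $N\ge3$, and let $\Sigma$ be any covariance matrix with positive diagonal. Choose $c$ so that $\P(|t_{N-1}|\le c)=(1-\alpha)^{1/k}$. Then the intervals $\bar x_i\pm c\,s_i/\sqrt N$ cover $\mu_1,\dots,\mu_k$ simultaneously with probability at least $1-\alpha$.
\end{corollary}

No smaller $c$ will do, since equality holds for diagonal $\Sigma$. One case of the classical question is not decided here, namely $N=2$: our counterexample for $\nu=1$ has $R_0\ne R$.

Our reduction to determinants resembles the method of Ernst, Shepp and Wyner \cite{ESW} for Yule's nonsense correlation. They removed the square roots from a self-normalized ratio by integrating the joint Laplace transform of its quadratic forms over scale parameters. They then factored that transform, a Fredholm determinant, into one small determinant per mode. Two similar steps turn (\ref{goal}) into a determinant inequality. We prove that inequality by decoupling the modes, the first two together and the others one at a time.

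The decoupling draws on several known ideas. For the first two modes we count polynomials vanishing along hyperplanes, as in the theory of partial Bergman kernels (\cite{RS}). The outcome is a quantitative form of Ball's complex plank theorem \cite{Ball}. For the other modes we use a multidimensional form of Boole's measure-preserving transformation (see \cite{AF}, and \cite{PM} for a related Gaussian identity). Applying the Euler--Jacobi formula to the critical points of a real hyperplane arrangement is an idea we take from the work of Mart\'inez and Ortega-Moreno \cite{MOM} on the polarization problem; see also \cite{Ambrus}. With a single pole at the origin, our Proposition \ref{boole} yields the Gaussian product inequality of Ouimet and Greaves \cite{OG}, and we claim no novelty for that case. Here we need arbitrarily many poles, placed at Chebyshev nodes.

In \S\ref{sec2} we carry out the reduction to determinants and prepare the change of variables. In \S\ref{sec3} we prove the determinant inequality, deduce Theorem \ref{main}, and give its extensions.

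\section{Results needed for bounding the coverage probability}\label{sec2}

In \S\ref{sec21} we remove the ratios from the problem, and in \S\ref{sec22} we express what remains through a function $F$. In \S\ref{sec23} we prove an auxiliary inequality for one Gaussian vector.

It costs little to allow unequal weights. From now on,
\begin{equation}\label{weights}
X_i=\sum_{l\ge1}\lambda_l(Y_i^l)^2,\qquad \lambda_1\ge\lambda_2\ge\cdots\ge0,\qquad 0<\sum_l\lambda_l<\infty,
\end{equation}
and $T_i=Y_i^0/\sqrt{X_i}$. We call $Y^l$ the $l$th mode. Student's case is $\lambda_l=1/\nu$ for $l\le\nu$ and $\lambda_l=0$ otherwise. The letter $Z$, with or without indices, denotes independent standard normal variables that are independent of all the $Y^l$.

\subsection{Rewriting the coverage probability}\label{sec21}

For $\beta\in[0,\infty)^k$, let
\[
D(\beta)=\E\left[\prod_{i=1}^k\left(1-e^{-\beta_iX_i}\right)\right].
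\]

\begin{proposition}\label{mixture}
We have
\[
\P(|T_i|\le c_i\text{ for all }i)\ \ge\ \frac1{\pi^k}\int_{(0,\pi)^k}D\left(\frac{c_1^2}{2\sin^2u_1},\dots,\frac{c_k^2}{2\sin^2u_k}\right)du ,
\]
with equality when $R_0=I$, and in particular when $k=1$.
\end{proposition}

\begin{proof}
In polar coordinates $Z=r\sin u$, where $u$ is a uniform angle, $r$ is independent of $u$, and $\P(r^2>s)=e^{-s/2}$. This gives Craig's formula \cite{Craig},
\begin{equation}\label{craig}
\P(Z^2>s)=\frac1\pi\int_0^\pi\exp\left(-\frac{s}{2\sin^2u}\right)du,\qquad s\ge0 .
\end{equation}
Condition on $X$ and apply (\ref{sidak}) to $Y^0$. The coverage probability is then at least $\E\prod_i G(c_i^2X_i)$, where $G(s)=\P(Z^2\le s)$, with equality if $R_0=I$. Insert (\ref{craig}) in each factor and use Fubini's theorem.
\end{proof}

\subsection{Calculating the Laplace transform $F$}\label{sec22}

Define
\[
F(\beta)=\E\left[e^{-\sum_i\beta_iX_i}\right],\qquad \Lambda(\mu)=\prod_{l\ge1}(1+2\lambda_l\mu).
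\]
For $J\subseteq\{1,\dots,k\}$, let $\beta_J$ be $\beta$ with the entries outside $J$ set to zero.

\begin{proposition}\label{laplace}
Let $B=\mathrm{diag}(\beta)$, and let $\mu_1,\dots,\mu_k$ be the eigenvalues of $R^{1/2}BR^{1/2}$. Then
\[
F(\beta)=\prod_{l\ge1}\det(I+2\lambda_lRB)^{-1/2}=\prod_{j=1}^k\Lambda(\mu_j)^{-1/2},
\qquad
D(\beta)=\sum_J(-1)^{|J|}F(\beta_J).
\]
\end{proposition}

\begin{proof}
The modes are independent, and $\sum_i\beta_i(Y_i^l)^2$ has the law of $\sum_j\mu_jZ_j^2$. Mode $l$ therefore contributes the factor $\prod_j(1+2\lambda_l\mu_j)^{-1/2}$ to $F$. The formula for $D$ follows by expanding the product that defines it.
\end{proof}

By Propositions \ref{mixture} and \ref{laplace}, inequality (\ref{goal}) will follow from
\begin{equation}\label{detineq}
\sum_J(-1)^{|J|}F(\beta_J)\ \ge\ \prod_{i=1}^k\left(1-\Lambda(\beta_i)^{-1/2}\right).
\end{equation}
The right side is the value of the left side at $R=I$. Hadamard's inequality says that each $F(\beta_J)$ is smallest at $R=I$, but the alternating signs prevent a termwise comparison.

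\subsection{A change of variables}\label{sec23}

We use the Euler--Jacobi formula in the following form (see \cite[Chapter 5, \S2]{GH}). Let $P_1,\dots,P_k$ be polynomials on $\C^k$ of degrees $d_1,\dots,d_k\ge1$, whose top-degree homogeneous parts have no common zero other than $0$. By B\'ezout's theorem they have $\prod_id_i$ common zeros, counted with multiplicity. If these zeros are distinct, then
\begin{equation}\label{EJ}
\sum_{y:\,P(y)=0}\frac{g(y)}{\det P'(y)}=0\qquad\text{for every polynomial $g$ with }\deg g<\sum_i(d_i-1).
\end{equation}

\begin{proposition}\label{boole}
Let $Y\sim N(0,R)$, where $R$ is a nonsingular correlation matrix. For each $i$, let
\[
\eta_i(s)=\sum_{p=1}^{n_i}\frac{w_{ip}}{s-b_{ip}},
\]
where $n_i\ge1$, the $w_{ip}$ are positive, and $b_{i1},\dots,b_{in_i}$ are distinct real numbers. Then
\begin{equation}\label{booleineq}
\E\left[\prod_{i=1}^k\exp\left(Y_i\eta_i(Y_i)-\tfrac12\eta_i(Y_i)^2\right)\right]\ge1 .
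\end{equation}
\end{proposition}

\begin{proof}
Put $A=R^{-1}$ and $\eta(y)=(\eta_1(y_1),\dots,\eta_k(y_k))$.

\emph{Step 1: the real solutions.} The hyperplanes $y_i=b_{ip}$ cut $\R^k$ into $\prod_i(n_i+1)$ open boxes. Fix $\xi\in\R^k$. On each box, the function
\[
\tfrac12y^TAy-\xi\cdot y-\sum_{i,p}w_{ip}\log|y_i-b_{ip}|
\]
is strictly convex, and it tends to $+\infty$ at the boundary and at infinity. Hence the equation
\begin{equation}\label{system}
Ay-\eta(y)=\xi
\end{equation}
has exactly one solution in each box. Let $\mathcal Y(\xi)$ be the set of these solutions. The map $y\mapsto Ay-\eta(y)$ has Jacobian
\[
\Delta(y)=\det\left(A+\mathrm{diag}(-\eta_i'(y_i))\right)>0,
\]
so it is a diffeomorphism of each box onto $\R^k$.

\emph{Step 2: two sums over the solutions.} We claim that for every $\xi$,
\begin{equation}\label{sums}
\sum_{y\in\mathcal Y(\xi)}\frac{\eta_i(y_i)\eta_j(y_j)}{\Delta(y)}=0\quad(i\ne j),
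\qquad
S(\xi):=\sum_{y\in\mathcal Y(\xi)}\frac1{\Delta(y)}\ge\frac1{\det A}.
\end{equation}
Write $\eta_i=r_i/q_i$, where $q_i=\prod_p(y_i-b_{ip})$ and $\deg r_i=n_i-1$. Let $q=\prod_iq_i$ and $n=\sum_in_i$. The polynomials
\[
P_i=q_i\,\big((Ay)_i-\xi_i\big)-r_i
\]
have degrees $n_i+1$ and top-degree parts $y_i^{n_i}(Ay)_i$. A common zero of these parts with nonempty support $J$ would give a null vector of the principal submatrix $A_J$, which is impossible. By B\'ezout's theorem, $\mathcal Y(\xi)$ is therefore the whole zero set of $P$ in $\C^k$. On this set $\det P'=q\Delta$. Formula (\ref{EJ}) with $g=r_ir_j\prod_{l\ne i,j}q_l$, which has degree $n-2$, gives the first claim.

For the second claim, let $\xi'=\xi+\delta e_i$ with $\delta\ne0$, and replace $P_i$ by $P_i(P_i-\delta q_i)$. The top-degree parts again have only the trivial common zero, and the zero set is now the disjoint union of $\mathcal Y(\xi)$ and $\mathcal Y(\xi')$. The new Jacobian equals $-\delta q_iq\Delta$ on $\mathcal Y(\xi)$ and $\delta q_iq\Delta$ on $\mathcal Y(\xi')$. The degree bound in (\ref{EJ}) becomes $n+n_i+1$, so we may take $g=q_iq$. We obtain $S(\xi')=S(\xi)$, and thus $S$ is constant.

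Every point $y$ of every box solves (\ref{system}) for some $\xi$, so this constant is at least $1/\Delta(y)$. Along $y=(s,\dots,s)$ with $s\to\infty$ we have $\Delta(y)\to\det A$. This proves (\ref{sums}).

\emph{Step 3: integration.} Let $\varphi$ be the density of $Y$, and set
\[
h(y)=\varphi\big(y-R\eta(y)\big)=\varphi(y)\exp\left(y\cdot\eta-\tfrac12\eta^TR\eta\right),
\qquad
v(y)=\sum_{i<j}R_{ij}\eta_i(y_i)\eta_j(y_j).
\]
Since $s\eta_i(s)$ is bounded for large $|s|$, we have $|y\cdot\eta|\le C(1+|\eta|)$. As $R$ is positive definite, it follows that $(1+|\eta|^2)h\le C'\varphi$. Thus $h$ and $vh$ are integrable.

Substitute $\xi=Ay-\eta(y)$ on each box, so that $h(y)=\varphi(R\xi)$. Since $\int\varphi(R\xi)\,d\xi=\det A$, the relations (\ref{sums}) give $\int h\ge1$ and $\int vh=0$. Finally, because $R_{ii}=1$, the left side of (\ref{booleineq}) equals
\[
\int he^{v}\ \ge\ \int h(1+v)\ \ge\ 1 .\qedhere
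\]
\end{proof}

\section{Obtaining the inequality for the Student statistics}\label{sec3}

We derive (\ref{detineq}) from a stronger statement, whose proof occupies \S\ref{sec31}--\S\ref{sec33}.

\begin{theorem}\label{orthant}
Suppose that $\lambda_1=\lambda_2$ in (\ref{weights}). Then for all bounded, nonnegative, nondecreasing functions $g_1,\dots,g_k$,
\[
\E\left[\prod_{i=1}^kg_i(X_i)\right]\ \ge\ \prod_{i=1}^k\E\left[g_i(X_i)\right].
\]
In particular, the determinant inequality (\ref{detineq}) holds.
\end{theorem}

The proof has two ingredients. Proposition \ref{two} replaces the first two modes by vectors with independent coordinates. Proposition \ref{one} shows that, once one such vector is present, a further mode can be replaced as well. We write $t^+=\max(t,0)$.

\subsection{Decoupling the first two modes}\label{sec31}

Two real modes form one complex mode. We first work at a fixed radius and then integrate over the scale. Let $d\ge2$, and let $\sigma$ be the uniform probability measure on the unit sphere of $\C^d$.

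\begin{proposition}\label{sphere}
Let $\ell_1,\dots,\ell_k$ be linear forms of norm one on $\C^d$. If $a_i\ge0$ and $a=\sum_ia_i<1$, then
\[
\sigma\{z:\ |\ell_i(z)|^2\ge a_i\text{ for all }i\}\ \ge\ (1-a)^{d-1}.
\]
\end{proposition}

\begin{proof}
Let $H_n\subset L^2(\sigma)$ be the space of homogeneous holomorphic polynomials of degree $n$. Its dimension is $\delta_n=\binom{n+d-1}{d-1}$. The monomials $z^\gamma$ with $|\gamma|=n$ are orthogonal, and $\|z^\gamma\|^2=\gamma!/(n!\,\delta_n)$.

For a subspace $V\subseteq H_n$ with orthonormal basis $(p_j)$, put
\[
K_V(z)=\sum_j|p_j(z)|^2=\sup\{|p(z)|^2:\ p\in V,\ \|p\|\le1\}.
\]
The first expression gives $\int K_V\,d\sigma=\dim V$. The second shows that $K_V$ increases with $V$.

Let $m_i=\lfloor na_i\rfloor$ and $m=\sum_im_i$. Let $V_i$ consist of the elements of $H_n$ that are divisible by $\ell_i^{m_i}$. In unitary coordinates with $z_1=\ell_i(z)$, this space is spanned by the monomials with $\gamma_1\ge m_i$. Hence, on the sphere,
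\[
K_{V_i}(z)=\delta_n\sum_{|\gamma|=n,\ \gamma_1\ge m_i}\frac{n!}{\gamma!}|z^\gamma|^2
=\delta_n\,\P\left(\mathrm{Bin}(n,|\ell_i(z)|^2)\ge m_i\right).
\]
The space $V=\ell_1^{m_1}\cdots\ell_k^{m_k}H_{n-m}$ has dimension $\delta_{n-m}$ and lies in every $V_i$. Therefore
\[
\frac{\delta_{n-m}}{\delta_n}\ \le\ \int\min_i\P\left(\mathrm{Bin}(n,|\ell_i(z)|^2)\ge m_i\right)d\sigma(z).
\]
Let $n\to\infty$. The left side tends to $(1-a)^{d-1}$. The integrand is at most one, and by the law of large numbers it tends to zero wherever $|\ell_i(z)|^2<a_i$ for some $i$. Dominated convergence on that set finishes the proof.
\end{proof}

\begin{proposition}\label{two}
For all real $t_1,\dots,t_k$,
\[
\P\left((Y_i^1)^2+(Y_i^2)^2>t_i\text{ for all }i\right)\ \ge\ \prod_ie^{-t_i^+/2}.
\]
\end{proposition}

\begin{proof}
The variables $(Y_i^1)^2+(Y_i^2)^2$ are nonnegative and have no atoms. We may thus assume $t_i\ge0$ and ignore the difference between $>$ and $\ge$.

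Choose unit vectors $v_i\in\R^d$, with $d\ge2$, such that $v_i\cdot v_j=R_{ij}$, and let $\ell_i(z)=v_i\cdot z$. Let $\zeta\in\C^d$ have independent standard normal real and imaginary parts. Then $(|\ell_i(\zeta)|^2)_i$ has the law of $((Y_i^1)^2+(Y_i^2)^2)_i$. The direction $\zeta/|\zeta|$ has law $\sigma$. It is independent of $|\zeta|^2/2$, whose density is $s^{d-1}e^{-s}/(d-1)!$.

Put $\tau=\sum_it_i/2$. For $s>\tau$, apply Proposition \ref{sphere} with $a_i=t_i/(2s)$. The probability in question is at least
\[
\int_\tau^\infty\left(1-\frac\tau s\right)^{d-1}\frac{s^{d-1}e^{-s}}{(d-1)!}\,ds=e^{-\tau}.\qedhere
\]
\end{proof}

\subsection{Decoupling one further mode}\label{sec32}

Repeated use of Proposition \ref{two} would suffice for even $\nu$. Odd $\nu$ and unequal weights require the next result.

\begin{proposition}\label{one}
Let $Y\sim N(0,R)$ be independent of $Z_1,\dots,Z_k$. For all real $t_1,\dots,t_k$,
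\[
\P\left(Y_i^2+Z_i^2>t_i\text{ for all }i\right)\ \ge\ \prod_ie^{-t_i^+/2}.
\]
\end{proposition}

\begin{proof}
Discard the coordinates with $t_i\le0$, and write $t_i=a_i^2$ with $a_i>0$. Let $f_a(s)=\P(s^2+Z^2>a^2)$. We must show that
\begin{equation}\label{target}
\E\left[\prod_if_{a_i}(Y_i)\right]\ge\prod_ie^{-a_i^2/2}.
\end{equation}
Each $f_a$ is bounded and continuous. Replacing $R$ by $(1-\varepsilon)R+\varepsilon I$ and letting $\varepsilon\to0$, we may assume that $R$ is nonsingular.

Let $\mathsf T_m$ and $\mathsf U_m$ be the Chebyshev polynomials, so that $\mathsf T_m(\cos\theta)=\cos m\theta$ and $\mathsf U_{m-1}(\cos\theta)=\sin m\theta/\sin\theta$. They satisfy
\[
\mathsf T_m(x)=x\mathsf U_{m-1}(x)-\mathsf U_{m-2}(x),\qquad \mathsf T_m(x)^2-(x^2-1)\mathsf U_{m-1}(x)^2=1 .
\]
For $m\ge2$ and $a>0$, define
\[
\eta(s)=s-a\,\frac{\mathsf T_m(s/a)}{\mathsf U_{m-1}(s/a)} .
\]
By the first identity, this rational function vanishes at infinity. Its poles and residues can be read from $\eta(a\cos\theta)=a\cos\theta-a\sin\theta\cot m\theta$, which gives
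\[
\eta(s)=\sum_{p=1}^{m-1}\frac{(a^2/m)\sin^2(p\pi/m)}{s-a\cos(p\pi/m)} .
\]
Thus $\eta$ has the form required in Proposition \ref{boole}. By the second identity,
\[
s\eta-\frac{\eta^2}2=\frac{s^2-(s-\eta)^2}2=\frac{a^2}2-\frac{a^2}{2\,\mathsf U_{m-1}(s/a)^2}.
\]
Proposition \ref{boole} therefore yields
\begin{equation}\label{cheb}
\E\left[\prod_if_{a_i,m}(Y_i)\right]\ge\prod_ie^{-a_i^2/2},
\qquad
f_{a,m}(s)=\exp\left(-\frac{a^2}{2\,\mathsf U_{m-1}(s/a)^2}\right).
\end{equation}

We claim that $f_{a,m}\to f_a$ weak-$*$ in $L^\infty(\R)$ as $m\to\infty$. Note that $0\le f_{a,m}\le1$. For $|s|>a$ we have $|\mathsf U_{m-1}(s/a)|\to\infty$, so $f_{a,m}(s)\to1=f_a(s)$. For $s=a\cos\theta$ with $0<\theta<\pi$,
\[
f_{a,m}(s)=\Phi(\theta,m\theta),\qquad \Phi(\theta,u)=\exp\left(-\frac{a^2\sin^2\theta}{2\sin^2u}\right).
\]
The function $\Phi$, set to zero where $\sin u=0$, is bounded and continuous on $(0,\pi)\times\R$ and has period $\pi$ in $u$. Split any compact subinterval of $(0,\pi)$ into pieces of length $\pi/m$ and use uniform continuity. This shows that $\Phi(\theta,m\theta)$ converges weak-$*$ to the average $\pi^{-1}\int_0^\pi\Phi(\theta,u)\,du$. By (\ref{craig}), this average is $\P(Z^2>a^2-s^2)=f_a(s)$, which proves the claim.

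It follows that
\[
\int\psi(y)\prod_if_{a_i,m}(y_i)\,dy\ \longrightarrow\ \int\psi(y)\prod_if_{a_i}(y_i)\,dy
\]
whenever $\psi$ is a product of integrable functions of one variable. Finite sums of such products are dense in $L^1(\R^k)$, and all the factors $f_{a_i,m}$ are bounded by one. The convergence thus holds for every $\psi\in L^1(\R^k)$. Taking $\psi$ to be the density of $Y$ turns (\ref{cheb}) into (\ref{target}).
\end{proof}

\subsection{Assembling the modes}\label{sec33}

\noindent\textbf{Proof of Theorem \ref{orthant}.}
Write $g_i(X_i)=\int_0^\infty\mathbf 1\{g_i(X_i)>s\}\,ds$. Since $g_i$ is nondecreasing and $X_i$ has no atoms, it suffices to prove
\begin{equation}\label{upper}
\P(X_i>t_i\text{ for all }i)\ \ge\ \prod_i\P(X_i>t_i).
\end{equation}
The partial sums in (\ref{weights}) increase to $X_i$, so we may assume that only $\lambda_1,\dots,\lambda_L$ are positive, where $L\ge2$. For $0\le m\le L$, let
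\[
p_m=\P\left(\sum_{l\le m}\lambda_l(Z_i^l)^2+\sum_{m<l\le L}\lambda_l(Y_i^l)^2>t_i\text{ for all }i\right).
\]
Then (\ref{upper}) says that $p_0\ge p_L$.

Recall that $\P(Z_1^2+Z_2^2>t)=e^{-t^+/2}$. Conditioning on $Y^3,\dots,Y^L$ and using $\lambda_1=\lambda_2$, we obtain $p_0\ge p_2$ from Proposition \ref{two}.

Now let $3\le m\le L$. The variable $\lambda_1((Z_i^1)^2+(Z_i^2)^2)$ has Laplace transform
\[
\frac1{1+2\lambda_1\beta}
=\frac1{1+2\lambda_m\beta}\left(\frac{\lambda_m}{\lambda_1}+\frac{1-\lambda_m/\lambda_1}{1+2\lambda_1\beta}\right).
\]
Because $\lambda_m\le\lambda_1$, the expression in parentheses is the transform of a probability law on $[0,\infty)$. The factor before it is the transform of $\lambda_m$ times a sum of two independent normal squares. In both $p_{m-1}$ and $p_m$ we may therefore replace $\lambda_1((Z_i^1)^2+(Z_i^2)^2)$ by $\lambda_mZ_i^2+V_i$, where the $Z_i$ and the $V_i$ are independent of each other and of everything else.

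Condition on all variables except $Y^m$, $Z^m$ and $Z_1,\dots,Z_k$. The events defining $p_{m-1}$ and $p_m$ become
\[
\{(Y_i^m)^2+Z_i^2>s_i\text{ for all }i\}\qquad\text{and}\qquad\{(Z_i^m)^2+Z_i^2>s_i\text{ for all }i\},
\]
with the same numbers $s_i$. Proposition \ref{one} gives $p_{m-1}\ge p_m$. Hence $p_0\ge p_2\ge\cdots\ge p_L$.

Finally, the choice $g_i(x)=1-e^{-\beta_ix}$ and Proposition \ref{laplace} give (\ref{detineq}). \qed

\subsection{One degree of freedom}\label{sec34}

The next example uses evenly spaced lines in the plane. This configuration appears in the study of Gaussian minima, with three lines in an example of van Handel (see \cite{MZ}) and with any number of lines in \cite{Kunisky}.

\begin{proposition}\label{counter}
Let $\nu=1$, $R_0=I$, $R_{ij}=\cos((i-j)\pi/k)$ and $c_i=4k/\pi$. Then (\ref{goal}) fails for all large $k$.
\end{proposition}

\begin{proof}
The right side of (\ref{goal}) is $\left(\frac2\pi\arctan\frac{4k}\pi\right)^k$, which tends to $e^{-1/2}>0.606$.

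Write $Y_j^1=r\sin(\Theta+j\pi/k)$, where $(r,\Theta)$ are the polar coordinates of a standard normal vector in the plane. The fractional part $U$ of $k\Theta/\pi$ is uniform on $(0,1)$. For $k\ge2$, two distinct angles $\Theta+j\pi/k$ are congruent modulo $\pi$ to $\pi U/k$ and $-\pi(1-U)/k$. On the coverage event, the two corresponding numerators have absolute values at most $4rU$ and $4r(1-U)$. Integrating over $U$, we bound the left side of (\ref{goal}) by
\[
\E\left(1-\frac{|Z_1|+|Z_2|}{4r}\right)^+ .
\]
In polar coordinates, $|Z_1|+|Z_2|=4ar'$. Here $r'$ is an independent copy of $r$, and $a=(|\cos\psi|+|\sin\psi|)/4$ for an independent uniform angle $\psi$. Thus $\E a=1/\pi$ and $\E a^2=(1+2/\pi)/16$. Since $\P(r'/r\le x)=x^2/(1+x^2)$,
\[
\E\left[\left(1-\frac{ar'}r\right)^+\,\middle|\ a\right]=\int_0^1\frac{s^2\,ds}{a^2+s^2}=1-\frac{\pi a}2+a\arctan a\le1-\frac{\pi a}2+a^2 .
\]
The left side of (\ref{goal}) is therefore at most $\frac12+\frac{1+2/\pi}{16}<0.603$ for every $k\ge2$.
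\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}.}
For $\nu\ge2$ we have $\lambda_1=\lambda_2$, so (\ref{detineq}) holds by Theorem \ref{orthant}. Insert it in Proposition \ref{mixture}. The integral factors, and by the case $k=1$ of that proposition its $i$th factor is $\P(|T_i|\le c_i)$. This is (\ref{goal}). For $\nu=1$, use Proposition \ref{counter}. \qed

\subsection{Other self-normalized statistics}

Royen's theorem \cite{Royen} states that a centered Gaussian measure $\gamma$ on $\R^n$ satisfies $\gamma(K\cap K')\ge\gamma(K)\gamma(K')$ for all closed convex sets $K,K'$ symmetric about the origin. Using it in place of (\ref{sidak}) allows much more general numerators.

\begin{corollary}\label{general}
Suppose that $\lambda_1=\lambda_2$ in (\ref{weights}). Let $V$ be a centered Gaussian vector independent of $X$, and let $\|\cdot\|_1,\dots,\|\cdot\|_k$ be seminorms. Then
\[
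\P\left(\|V\|_i^2\le X_i\text{ for all }i\right)\ \ge\ \prod_i\P\left(\|V\|_i^2\le X_i\right).
\]
The same holds with $X_i$ replaced by $b_iX_i+b_i'X_i'$. Here $b_i,b_i'\ge0$, and $X'$ is a second vector of the same kind, independent of $(V,X)$, with its own weights and correlation matrix.
\end{corollary}

\begin{proof}
Put $g_i(x)=\P(\|V\|_i^2\le x)$. Conditioning on $X$ and applying Royen's theorem, we bound the left side below by $\E\prod_ig_i(X_i)$. Now apply Theorem \ref{orthant}. For the second statement, apply Theorem \ref{orthant} first to $X$ given $X'$. The resulting factors $\E[g_i(b_iX_i+b_i'X_i')\mid X']$ are nondecreasing functions of $X_i'$, so it applies again to $X'$.
\end{proof}

We record four consequences, each valid for arbitrary correlations between the responses.

\begin{enumerate}
\item \emph{$F$-tests.} Consider a multivariate normal linear model with at least two residual degrees of freedom, and one linear hypothesis for each response. The hypotheses may differ between responses. Take $V$ to be the projection of the error matrix onto the column space of the design. Corollary \ref{general} shows that the $F$-test $p$-values of the true hypotheses satisfy
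\[
\P(p_i\ge\alpha_i\text{ for all true }i)\ \ge\ \prod_{i\text{ true}}(1-\alpha_i).
\]
Hence the \Sidak{} procedure controls the familywise error rate. So does its step-down version: with $k_0$ true hypotheses, it errs only if some true $p$-value is at most $1-(1-\alpha)^{1/k_0}$.

\item \emph{Sample correlations.} Let $\hat\rho_i$ be the sample correlation of response $i$ with a common nonconstant regressor that is independent of the responses. For $N\ge4$, the product inequality holds for the events $\{|\hat\rho_i|\le c_i\}$. This follows from the previous case by conditioning on the regressor.

\item \emph{Behrens--Fisher statistics.} Take two independent normal samples with a common mean vector, sizes $N,N'\ge3$, and unrelated covariance matrices. By the second part of Corollary \ref{general}, inequality (\ref{goal}) holds for
\[
T_i=\frac{\bar x_i-\bar x_i'}{\sqrt{s_i^2/N+s_i'^2/N'}} .
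\]

\item \emph{Wiener processes.} Let $(W_1,\dots,W_k)$ be a Wiener process with correlation matrix $R$. Put $B_i(t)=W_i(t)-tW_i(1)$ and
\[
T_i=\frac{W_i(1)}{\sqrt{\int_0^1B_i(t)^2dt-\left(\int_0^1B_i(t)\,dt\right)^2}} .
\]
Expanding $B_i$ in $\sqrt2\cos2\pi nt$ and $\sqrt2\sin2\pi nt$, as in \cite{Watson}, gives modes that are independent of $W(1)$. The weights are $(2\pi n)^{-2}$, each occurring twice. Hence (\ref{goal}) holds for these $T_i$ as well.
\end{enumerate}

\subsection{Open Problems}

The first problem is whether (\ref{goal}) holds for $\nu=1$ when $R_0=R$, that is, for samples of size two. Proposition \ref{counter} shows that a proof would have to use the dependence among the numerators, which Proposition \ref{mixture} discards. The second is to weaken the condition $\lambda_1=\lambda_2$. The weights $1/(\pi n)^2$ are of special interest, because they belong to the empirical variance of a Wiener path, which appears in the denominator of Yule's correlation. The third is to prove an analogue of (\ref{goal}) for Hotelling statistics computed on correlated blocks of responses.

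\end{document}
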